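\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\p}{\partial}

\begin{document}
\title[Polynomial first integrals of affine connections]{Polynomial first integrals of affine connections on surfaces: sharp bounds in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find sharp bounds for the number of independent first integrals of any given degree $k$ for the geodesic flow of an affine connection on a surface. Unless the connection is projectively flat, this number is at most $\lfloor (k+2)^2/4\rfloor$, and at most $(\lfloor k/2\rfloor+1)^2$ if the Ricci tensor is symmetric. The case $k=3$ proves Kruglikov's conjecture that a metric of non--constant curvature has at most four cubic integrals. We identify the metrics which attain the bound, and give extremal examples in all degrees.
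\end{abstract}
\maketitle

\section{Introduction}
Contatto and Dunajski \cite[Theorem 1.1]{CD} determined how many linear first integrals an affine connection on a surface admits. Locally there are three if and only if the connection is projectively flat with symmetric Ricci tensor, and there can be exactly two only if the Ricci tensor is not symmetric. For integrals of higher degree much less is known, even for metrics. A metric of constant curvature has six quadratic and ten cubic local integrals. Any other metric has at most four quadratic integrals \cite{Koenigs}, and those with exactly four are the Darboux--Koenigs metrics. Kruglikov \cite[Theorem 8]{Kr08} proved that a metric of non--constant curvature has at most seven cubic integrals, and conjectured that the true bound is four. Matveev and Shevchishin \cite{MS} confirmed this `big gap' conjecture for metrics with a Killing vector. We know of no earlier sharp bound for general metrics of non--constant curvature in any degree above two.

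In Theorem \ref{main} we give the sharp bounds in all degrees, and for all affine connections. The cases of equality are the subject of Theorem \ref{rigid}, and examples are constructed in \S\ref{sec_ex}.

\vskip5pt
To state the results, let $\nabla$ be a torsion--free affine connection of class $C^4$ on a connected surface $\Sigma$. In local coordinates $X^a=(X,Y)$ its geodesic spray is
\[
\xi=\dot X^a\frac{\p}{\p X^a}-\Gamma^a_{bc}\dot X^b\dot X^c\frac{\p}{\p \dot X^a}.
\]
An {\em integral of degree $k$} is a $C^1$ function $\kappa=K_{a_1\dots a_k}(X)\dot X^{a_1}\cdots\dot X^{a_k}$ on $T\Sigma$ with $\xi\kappa=0$, that is
\begin{equation}\label{killing}
\nabla_{(a_0}K_{a_1\dots a_k)}=0.
\end{equation}
These integrals form a vector space $\I_k=\I_k(\Sigma)$, whose dimension we denote by $n_k$. We call $\nabla$ {\em special} if its Ricci tensor is symmetric, or equivalently if it locally preserves an area form. It is {\em projectively flat} if its unparametrised geodesics are straight lines in suitable local coordinates. This happens if and only if the projective Cotton tensor vanishes \cite{Liouville}. A Levi--Civita connection is special, and it is projectively flat exactly when the curvature is constant.

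\begin{theo}\label{main}
Let $k\geq 1$.
\begin{enumerate}
\item[(a)] If $\nabla$ is projectively flat and special, then $n_k\leq (k+1)(k+2)/2$, with equality if $\Sigma$ is simply connected.
\item[(b)] If $\nabla$ is projectively flat and not special, then $n_k\leq k(k+1)/2$.
\item[(c)] If $\nabla$ is not projectively flat, then $n_k\leq\lfloor (k+2)^2/4\rfloor$.
\item[(d)] If $\nabla$ is special and not projectively flat, then $n_k\leq(\lfloor k/2\rfloor+1)^2$.
\end{enumerate}
Each bound is attained for every $k$, and the last one is attained by a Riemannian metric. In particular, a metric of non--constant curvature and of any signature has at most four linearly independent cubic integrals.
\end{theo}

Part (a) is classical and is listed for comparison. For $k=1$, parts (a), (c) and (d) reduce to the count in \cite{CD}. For $k=1,2,3,\dots$ the bounds in (c) are $2,4,6,9,12,16,\dots$, and those in (d) are $1,4,4,9,9,16,\dots$.

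\begin{theo}\label{rigid}
Suppose that the open set $\Sigma_0$ on which the Cotton tensor is non--zero is not empty. The following conclusions hold in a neighbourhood of each point of an open dense subset of $\Sigma_0$.
\begin{enumerate}
\item[(a)] If $n_k>(k+2)(k+3)/6$ for some $k$, then $\nabla$ is projectively equivalent to a connection with four independent quadratic integrals. This applies whenever the bound in Theorem \ref{main}(c) is attained with $k\geq 2$.
\item[(b)] If $\nabla$ is special and $n_k=(\lfloor k/2\rfloor+1)^2$ for one $k\notin\{1,3\}$, then $\nabla$ has a linear integral and four independent quadratic integrals, and it attains the bound of Theorem \ref{main}(d) in every degree.
\item[(c)] If $\nabla$ is the Levi--Civita connection of a metric and $n_3=4$, then the metric has a non--zero Killing vector.
\end{enumerate}
\end{theo}

Thus, near generic points, the extremal metrics for $k=2$ and for each $k\geq4$ are the Darboux--Koenigs metrics. The extremal Riemannian metrics for $k=3$ are those classified in \cite{MS}.

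The proofs use a projective surface $Z$ built from the integrals, on which the points of $\Sigma$ appear as rational curves. This is an algebraic version of the twistor correspondence of \cite{Hitchin}, and it needs no analyticity assumption. As in \cite{HN}, the curves may be singular. Their self--intersection number controls $n_k$ by an estimate familiar from the theory of varieties covered by rational curves \cite{PT,PR}, and it can equal one only for projectively flat connections. The improvement in (d) comes from a congruence at the points where the family of curves ramifies (Lemma \ref{congruence}). The method is two--dimensional, and we make no claim about higher dimensions.

\section{Killing operator of higher rank}\label{sec_killing}
We write $\kappa_p$ for the binary form obtained by restricting $\kappa$ to $T_p\Sigma$. The following lemma is known. The interpolation argument is that of Kruglikov and Matveev \cite{KM}.

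\begin{lemma}\label{basic}
Let $\nabla$ be of class $C^q$, $q\geq1$. Then $n_k\leq\binom{k+2}{2}$, and every integral is of class $C^q$. If $\kappa\neq 0$, then $\kappa_p\neq0$ for $p$ in an open dense set.
\end{lemma}
\begin{proof}
Let $U$ be a geodesically convex neighbourhood. In any open subset of $U$ we can choose points $p_0,\dots,p_k$, no three of which lie on a geodesic of $U$. If $\kappa$ vanishes on the tangent planes at $p_0,\dots,p_{j-1}$, then $\kappa_{p_j}$ vanishes in the $j$ directions leading to these points, and so lies in a space of dimension $k+1-j$. If $\kappa$ vanishes on all $k+1$ tangent planes, then $\kappa_p$ has $k+1$ distinct zeros for a dense set of $p\in U$, so $\kappa=0$ over $U$. Hence the interior of $\{p:\kappa_p=0\}$ is closed, which gives the last claim, and $n_k\leq\sum_{j=0}^k(k+1-j)$.

For the regularity near $p\in U$, choose $q_0,\dots,q_k\in U$ in distinct directions from $p$. The identities $\kappa_{p'}(\exp_{p'}^{-1}q_i)=\kappa_{q_i}(-\exp_{q_i}^{-1}p')$ and Lagrange interpolation express $\kappa_{p'}$ as a $C^q$ function of $p'$.
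\end{proof}

In particular, restriction to an open subset is injective on $\I_k$. It is therefore enough to prove each upper bound on one open set.

The existence test of \cite{CD} extends to all degrees by the standard prolongation procedure (compare \cite{Kr08,GL}). We record it to show what Theorem \ref{main} says about obstructions. It is not used in the proofs.

\begin{prop}\label{prolong}
Let $\nabla$ be smooth, and put $N=\binom{k+2}{2}$. The solutions of (\ref{killing}) correspond to the parallel sections of a connection $D$ on a bundle $\mathcal E$ of rank $N$. Locally $[D_1,D_2]=\Psi_0\otimes\Theta$, where $\Psi_0$ is a nowhere zero section of $\mathcal E$ and $\Theta$ is a section of $\mathcal E^*$. Let $\mathcal M$ be the matrix with rows $D_{a_1}\cdots D_{a_j}\Theta$, $0\leq j\leq N-1$. Near each point of an open dense set there are exactly $N-\operatorname{rank}\mathcal M$ independent integrals of degree $k$.
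\end{prop}
\begin{proof}
After $j-1$ differentiations, the symbol of (\ref{killing}) is the operator $v^a\p/\p x^a$, taking polynomials of bidegree $(j,k)$ in $(x,v)$ to those of bidegree $(j-1,k+1)$. Its kernel consists of the multiples of $(x^1v^2-x^2v^1)^j$. For $j\leq k+1$ the kernel has dimension $k+1-j$, and so the symbol is onto. Thus the $k$--jets of formal solutions form a bundle $\mathcal E$ of rank $N$, and each has a unique extension to order $k+1$. This extension defines $D$. By the symmetry of mixed derivatives, the curvature takes values in the line of those jets whose $(k-1)$--jet vanishes.

Let $W_j$ be the span of the derivatives of $\Theta$ of order at most $j$, and work where $W_0,\dots,W_{N-1}$ have locally constant ranks. Either $W_{N-1}=\mathcal E^*$, or $W_j=W_{j+1}$ for some $j\leq N-2$. In both cases $W_{N-1}$ is preserved by $D$. Its annihilator is then a flat subbundle which contains every parallel section.
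\end{proof}

\noindent{\bf Remarks}
\begin{itemize}
\item For $k=1$ the minors of $\mathcal M$ give the two invariants of \cite{CD}. Theorem \ref{main}(c) says that $\operatorname{rank}\mathcal M\geq\lfloor(k+1)^2/4\rfloor$ at generic points of $\Sigma_0$.
\item The restriction to a dense set is needed even for $k=1$ (compare \cite[\S3]{Kr08}). Take disjoint discs shrinking to a point $p$ of the Euclidean plane, and make a small non--flat rotationally symmetric change of the metric in each. All obstructions vanish by continuity. However, a Killing vector near $p$ would have to be a rotation about two different centres.
\end{itemize}

We regard one--forms as linear functions on $T\Sigma$. The projective change $\Gamma^a_{bc}\to\Gamma^a_{bc}+\delta^a_b\Upsilon_c+\delta^a_c\Upsilon_b$ adds a non--zero constant multiple of $d\Upsilon$ to the skew part of the Ricci tensor. On functions of degree $k$ in the velocities it acts by
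\begin{equation}\label{change}
\xi\kappa\longrightarrow\xi\kappa-2k\Upsilon\kappa.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(a) and (b)]
In suitable local coordinates $\nabla$ is obtained from the flat connection, with spray $\xi_0$, by a projective change $\Upsilon$. The integrals of degree $k$ are then the solutions of $\xi_0\kappa=2k\Upsilon\kappa$. Let $\mathcal P_j$ be the space of forms of degree $j$ in the three independent flat integrals $\dot X$, $\dot Y$, $X\dot Y-Y\dot X$. It has dimension $\binom{j+2}{2}$.

If $\Upsilon=df$, then the local integrals are $e^{2kf}\mathcal P_k$ by Lemma \ref{basic}. They form a local system on $\Sigma$, which gives (a).

For (b), work on a disc where $d\Upsilon\neq0$, and let $\kappa_0,\kappa$ be non--zero integrals of degree $k$. The space $\kappa_0\mathcal P_j+\kappa\mathcal P_j$ consists of integrals of degree $j+k$ for the connection defined by $k\Upsilon/(j+k)$. For large $j$ we have $2\binom{j+2}{2}>\binom{j+k+2}{2}$, so by Lemma \ref{basic} the sum is not direct. Hence $\kappa/\kappa_0$ is a quotient of two elements of $\mathcal P_j$.

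It follows that $\I_k=G\cdot W$, where $G$ is rational in the velocities and the subspace $W\subset\mathcal P_d$ has no common factor. The common zeros of $W$ in $\C\PP^2$ are finite in number. For $(X,Y)$ in a dense open set they are not on the line $\{[\dot X:\dot Y:X\dot Y-Y\dot X]\}$. There $G$ has no poles, and so it is a polynomial of degree $k-d\geq0$. If $d=k$, then $G$ is a non--zero function of $(X,Y)$ with $dG=2kG\Upsilon$, which contradicts $d\Upsilon\neq0$. Therefore $n_k\leq\dim\mathcal P_{k-1}$.
\end{proof}

\section{Rational curves in the space of geodesics}\label{sec_curves}
In this section and the next, $U$ is an arbitrary coordinate disc in $\Sigma_0$, and
\[
V=\I_k(U)\otimes\C,\qquad n=\dim V\geq n_k.
\]
By Lemma \ref{basic}, the complex--valued integrals on $U$ generate an integral domain. A quotient of two of them of equal degree will be called a {\em rational integral}. Rational integrals form a field of transcendence degree at most two over $\C$ (compare \cite{Matveev}). Indeed, three algebraically independent ones with a common denominator of degree $l$ would give $\binom{j+3}{3}$ independent integrals of degree $jl$. This contradicts Lemma \ref{basic} for large $j$.

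We shall repeatedly {\em shrink} $U$, that is, replace it by a smaller disc, not necessarily with the same centre. The space $V$ and the field of rational integrals are kept fixed. We allow the velocities to be complex, and use $t=\dot Y/\dot X$ as a coordinate on $\PP^1=\PP(T_pU\otimes\C)$. If a rational integral $z$ is independent of $t$ over an open set, then $\xi z=0$ forces it to be constant.

\begin{lemma}\label{degenerate}
Suppose that no two quotients of elements of $V$ are algebraically independent. Then $n\leq k+1$. If $n=k+1$, there are two independent linear integrals on an open subset of $U$.
\end{lemma}
\begin{proof}
We may assume $n\geq2$. The relations among the elements of $V$ then define an irreducible curve in $\PP(V^*)$. For generic $p$, the map from $\PP^1$ to this curve given by the forms $\kappa_p$ is not constant, so its image is dense. Hence a homogeneous polynomial in elements of $V$ which vanishes on $T_pU$ vanishes identically. In particular $n\leq k+1$.

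If $n=k+1$, choose a basis with $\kappa_i=\dot X^{k-i}\dot Y^i$ at $p$. The relations $\kappa_i\kappa_{j+1}=\kappa_{i+1}\kappa_j$ hold at $p$, and so everywhere. Thus $\kappa_i=\kappa_0z^i$. At points near $p$ write $z=\ell_1/\ell_0$ in lowest terms. Then $\ell_0^k$ divides $\kappa_0$, so $\ell_0$ and $\ell_1$ are linear. Scaling them so that $\kappa_0=\ell_0^k$ makes both of them integrals.
\end{proof}

\begin{lemma}\label{plane}
Let $z_1,z_2$ be algebraically independent rational integrals. After shrinking $U$, the irreducible equation $P(p;z_1,z_2)=0$ of the plane curve $t\mapsto(z_1,z_2)(p,t)$ can be chosen of class $C^4$ in $p$. For each $p$ we have, on this curve,
\begin{equation}\label{slope}
P_X+tP_Y=0,\qquad P_Y\not\equiv0.
\end{equation}
Moreover, $dz_1\wedge dz_2$ does not vanish identically along $\{p\}\times\PP^1$.
\end{lemma}
\begin{proof}
Shrink $U$ so that the parametrised curve is defined and non--constant for each $p$. Its degree is bounded. The polynomials of degree at most $l$ which vanish on it form the kernel of a matrix of class $C^4$ in $p$. So the degree is maximal on an open set, and there $P$ spans a one--dimensional kernel. Shrinking again, we normalise one coefficient of $P$ to be $1$.

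Applying $\xi$ to $P(p;z_1,z_2)=0$ gives $P_X+tP_Y=0$. Suppose that $P_Y$ vanishes on the curve for all $p\in U$. Then so does $P_X$. Both are therefore scalar multiples of $P$, and both are zero by the normalisation. So $P$ is independent of $p$, contrary to the algebraic independence of $z_1,z_2$. This gives (\ref{slope}) on a smaller disc.

Finally, differentiate $P=0$ with respect to $t$ and to $Y$. At a generic $t$, the covector $(P_{z_1},P_{z_2})$ annihilates $\p_t(z_1,z_2)\neq0$, but not $\p_Y(z_1,z_2)$. These two vectors are therefore independent.
\end{proof}

Suppose now that Lemma \ref{degenerate} does not apply. Let $F$ be a field generated over $\C$ by the quotients of elements of $V$ and by finitely many further real rational integrals. The extra generators are needed only in \S\ref{sec_special}, and will be specified there. By resolution of singularities, $F$ is the function field of a smooth projective surface $Z$, defined over $\R$, on which the rational map
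\[
\pi:Z\longrightarrow\PP(V^*)
\]
is a morphism. Let $L$ be the pull--back of the hyperplane class. Each $\kappa\in V$ gives a section $\tilde\kappa\in H^0(Z,L)$, and the map $\kappa\mapsto\tilde\kappa$ is injective. We write $K_Z$ for the canonical class. The facts about surfaces used below can be found in \cite{Beauville}. We use the Hodge index theorem in the following form: if $C^2>0$, $M\cdot C=0$ and $M^2\geq0$, then $M$ is numerically trivial.

Embed $Z$ in a projective space over $\R$. Its homogeneous coordinates are proportional to real integrals $A_0,\dots,A_l$ of a common degree. Shrink $U$ so that the greatest common divisor of the binary forms $(A_i)_p$ has constant degree. Cancelling it amounts to solving a linear system of constant rank, so we obtain a map
\[
\Phi:U\times\PP^1\longrightarrow Z
\]
which is of class $C^4$ and holomorphic in the second variable. Put
\[
f_p=\Phi(p,\cdot),\qquad C_p=f_p(\PP^1).
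\]
The pull--back by $\Phi$ of $h\in F$ is the rational integral $h$. By Lemma \ref{basic}, for any given curve in $Z$ we can shrink $U$ so that no $C_p$ is contained in it. This will be done without comment whenever a divisor is pulled back.

By (\ref{slope}), $t$ is a rational function on $C_p$. So $f_p$ is birational onto $C_p$, and the curves $C_p$ are all homologous. Write $C$ for any one of them, and set
\[
s=C^2,\qquad d=L\cdot C,\qquad \delta=\mbox{the arithmetic genus of }C.
\]
The binary forms $f_p^*\tilde\kappa$ have degree $d$ and no common zero. Therefore, for generic $p$,
\begin{equation}\label{gcd}
\kappa_p=G_p\cdot f_p^*\tilde\kappa\quad\mbox{for all }\kappa\in V,\qquad \deg G_p=k-d,
\end{equation}
where $G_p$ is the greatest common divisor of the forms $\kappa_p$. In particular $d\leq k$.

Choose an area form $\rho\,dX\wedge dY$ on $U$, parallel if $\nabla$ is special, and set
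\[
\mathrm{vol}=\rho^2\,dX\wedge dY\wedge d\dot X\wedge d\dot Y,\qquad
\mathbf E=\dot X^a\frac{\p}{\p\dot X^a},\qquad
\Omega=\iota_{\mathbf E}\iota_\xi\mathrm{vol}.
\]
The vectors $\xi$ and $\mathbf E$ are independent at every non--zero complex velocity. So $\Omega$ vanishes nowhere, and it spans the two--forms annihilated by $\xi$ and $\mathbf E$. If $z_1,z_2\in F$ are local coordinates on $Z$, it follows that $\Phi^*(dz_1\wedge dz_2)=J\Omega$, where $J$ is holomorphic and homogeneous of degree $-3$ in the velocities. For fixed $p$, these functions $J$ patch to a section of $f_p^*\OO(-K_Z)\otimes\OO(-3)$, which is non--zero by Lemma \ref{plane}. We call its divisor $R_p$ the {\em ramification divisor}, and put $r=\deg R_p\geq 0$. If $\omega$ is a non--zero rational two--form on $Z$ and $\Phi^*\omega=j_\omega\Omega$, then
\begin{equation}\label{hurwitz}
\dv (j_\omega)_p=f_p^*\dv\omega+R_p.
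\end{equation}
Taking degrees gives $K_Z\cdot C=-3-r$. The adjunction formula $2\delta-2=C^2+K_Z\cdot C$ becomes
\begin{equation}\label{adj}
s=1+r+2\delta.
\end{equation}

From now on we choose $Z$ and the disc $U$, among all the choices allowed above, so that $s$ is as small as possible.

\begin{prop}\label{surface}
With this choice:
\begin{enumerate}
\item[(i)] For each $z\in Z$ the closed set $\{p\in U: z\in C_p\}$ has empty interior.
\item[(ii)] The curves $C_p$ are linearly equivalent. If $\delta=0$, then $|C|$ has no base points, $h^0(Z,C)=s+2$, and $|C|$ restricts to a complete linear system on each $C_p$.
\item[(iii)] $s\geq2$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Otherwise, blowing up $z$ and its complex conjugate and shrinking $U$ would decrease $s$.

(ii) The Albanese map of $Z$ contracts the rational curve $C$. So the pull--back $M$ of an ample class satisfies $M\cdot C=0$ and $M^2\geq0$. As $s>0$, the Hodge index theorem shows that the Albanese map is constant. Thus $H^1(Z,\OO)=0$, and homologous divisors are linearly equivalent. If $\delta=0$, then $C_p\cong\PP^1$, and the remaining claims follow from the exact sequence
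\[
0\to H^0(Z,\OO)\to H^0(Z,C)\to H^0(\PP^1,\OO(s))\to0.
\]

(iii) Suppose $s=1$. Then $\delta=0$ by (\ref{adj}), and $|C|$ maps $Z$ onto $\PP^2$, taking each $C_p$ to a real line. Apply Lemma \ref{plane} to real affine coordinates $z_1,z_2$ on this plane. After a linear change and shrinking, $P=z_2-\zeta z_1-\eta$, with real $C^4$ functions $\zeta,\eta$ on $U$. By (\ref{slope}) we have $z_1=-\dot\eta/\dot\zeta$, and $z_1$ is not constant on $\{p\}\times\PP^1$. Hence $(\zeta,\eta)$ are local coordinates. The slope $d\eta/d\zeta=-z_1$ is constant along geodesics, so these are straight lines. This is impossible in $\Sigma_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
If Lemma \ref{degenerate} applies, then $n\leq k+1\leq\lfloor(k+2)^2/4\rfloor$. Otherwise, filter $H^0(Z,L)$ by the order of vanishing along $C$. For every $j\geq0$,
\begin{equation}\label{step}
h^0(Z,L-jC)-h^0(Z,L-(j+1)C)\leq h^0\big(C,(L-jC)|_C\big)\leq\max(d-js+1,0).
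\end{equation}
The second inequality is obtained by pulling sections back to $\PP^1$. It is strict if $\delta>0$ and $d-js>0$, because a complete linear system of positive degree embeds $\PP^1$, whereas $C$ is then singular. Summing (\ref{step}) gives
\begin{equation}\label{count}
n\leq h^0(Z,L)\leq\nu_s(d),\qquad\mbox{where}\quad \nu_s(d)=\sum_{j\geq0}\max(d-js+1,0).
\end{equation}
The function $\nu_s(d)$ is increasing in $d$ and non--increasing in $s$, and
\begin{equation}\label{nu}
\nu_2(d)=\Big\lfloor\frac{(d+2)^2}{4}\Big\rfloor,\qquad
\nu_3(d)=\Big\lfloor\frac{(d+2)(d+3)}{6}\Big\rfloor.
\end{equation}
The bound follows from $d\leq k$ and $s\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}(a)]
As $(k+2)(k+3)/6\geq k+1$, Lemma \ref{degenerate} does not apply. By (\ref{count}) and (\ref{nu}) we have $s=2$, so $\delta=0$ and $r=1$. A real basis of $H^0(Z,C)$ pulls back to four independent quadratic forms $w_0,\dots,w_3$ in the velocities, with no common zero. They are defined up to a common factor depending on $p$, and can be chosen real and of class $C^4$. Their quotients are rational integrals, so $\lambda=\xi w_i/w_i$ does not depend on $i$. It has no poles, and is therefore a one--form:
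\begin{equation}\label{cofactor}
\xi w_i=\lambda w_i,\qquad i=0,\dots,3.
\end{equation}
By (\ref{change}), the $w_i$ are integrals of the connection changed by $\Upsilon=\lambda/4$. The initial disc in $\Sigma_0$ was arbitrary, so this holds near each point of an open dense subset.
\end{proof}

\noindent{\bf Remark.} For a metric, the solutions of $\xi\kappa=\lambda\kappa$ with a given one--form $\lambda$ are called relative Killing tensors. It is conjectured in \cite[\S1]{Kr24} that $d\lambda=0$ whenever their number is maximal. By (\ref{change}), Theorem \ref{main}(b) and (c) confirm this on surfaces, in every degree.

\section{Special connections and metrics}\label{sec_special}
We keep the notation of \S\ref{sec_curves}. For $\tau\in\PP^1$ let $e(\tau)-1$ be the multiplicity of $\tau$ in $R_p$.

\begin{lemma}\label{mult}
Let $\Delta=\sum m_iB_i$ be a divisor on $Z$, with distinct irreducible components $B_i$. After shrinking $U$, the following holds for all $p$. If $f_p(\tau)\in B_i$, then $f_p(\tau)$ lies on no other component, and $\tau$ has multiplicity $e(\tau)$ in $f_p^*B_i$. In particular, its multiplicity in $f_p^*\Delta$ is $m_ie(\tau)$.
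\end{lemma}
\begin{proof}
By Proposition \ref{surface}(i), we may assume that $C_p$ misses the singular points of $\bigcup B_i$. Shrink $U$ so that the number of distinct points of each $f_p^*B_i$ is maximal. These points then have constant multiplicities, and are $C^1$ functions of $p$.

Let $t=\tau(p)$ be one of them, of multiplicity $e$. We may assume that it is finite. Take local coordinates on $Z$ with $B_i=\{z_1=0\}$, and put $u=t-\tau(p)$. Then
\[
z_1\circ\Phi=u^e\alpha,\qquad z_2\circ\Phi=\psi(p)+u\gamma,
\]
where $\alpha,\gamma$ are holomorphic in $u$, and $\alpha\neq0$ at $u=0$. By Proposition \ref{surface}(i), the function $\psi$ is not constant on any open set, so we may assume $d\psi\neq0$. Now
\[
\Phi^*(dz_1\wedge dz_2)=e\,u^{e-1}\alpha\,du\wedge d\psi+O(u^e).
\]
Here $du\wedge d\psi\neq0$, since $du$ involves $dt$ and $d\psi$ does not. Hence $e=e(\tau)$.
\end{proof}

Assume from now on that $\nabla$ is special, so that $\iota_\xi\mathrm{vol}$ is closed. Whenever Lemma \ref{degenerate} does not apply, we specify the extra generators of $F$, before constructing $Z$, as follows. Choose real $\kappa_0,\kappa_1,\kappa_2\in V$ such that the quotients $z_i=\kappa_i/\kappa_0$, $i=1,2$, are algebraically independent. The form $d\kappa_0\wedge d\kappa_1\wedge d\kappa_2$ is annihilated by $\xi$, so
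\[
d\kappa_0\wedge d\kappa_1\wedge d\kappa_2=\mathcal J\,\iota_\xi\mathrm{vol}
\]
for some function $\mathcal J$. Comparing coefficients shows that $\dot X\mathcal J$ and $\dot Y\mathcal J$ are polynomials of degree $3k-2$ in the velocities. So $\mathcal J$ is a polynomial of degree $3k-3$. Exterior differentiation gives $\xi\mathcal J=0$, and contraction with $\mathbf E$ gives
\[
dz_1\wedge dz_2=j\,\Omega,\qquad j=\frac{\mathcal J}{k\kappa_0^3}.
\]
By Lemma \ref{plane}, $j\neq0$. Put
\[
a=\frac{3}{\gcd(3,k)},\qquad b=\frac{k}{\gcd(3,k)}.
\]
Then $\kappa_0^aj^b$ is a real rational integral, and we include it in $F$. If $k=3$ and $\nabla$ comes from a metric with quadratic form $H$, we also include $H^3/\kappa_0^2$. Every rational two--form $\omega$ on $Z$ is $dz_1\wedge dz_2$ times an element of $F$, so $\xi j_\omega=0$.

\begin{lemma}\label{congruence}
After shrinking $U$, if $e(\tau)$ does not divide $b$, then $\kappa_p(\tau)=0$ for all $\kappa\in V$. In that case $d\leq k-1$.
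\end{lemma}
\begin{proof}
Let $\kappa$ run through a basis of $V$. The function $h=\kappa^aj^b$ belongs to $F$. Put $\Delta=\dv h-b\dv(dz_1\wedge dz_2)$. By (\ref{hurwitz}),
\[
f_p^*\Delta=a\dv\kappa_p+bR_p.
\]
If $e(\tau)\nmid b$, then $e(\tau)\geq2$, and so $\tau$ occurs in this divisor. By Lemma \ref{mult},
\[
a\operatorname{ord}_\tau\kappa_p+b\,(e(\tau)-1)\equiv0\pmod{e(\tau)}.
\]
Hence $\operatorname{ord}_\tau\kappa_p\neq0$. The last claim follows from (\ref{gcd}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(d)]
The case $k=1$ is contained in \cite{CD}. For a special connection, the first integrability condition found there says that every linear integral has zero wedge product with the Cotton one--form. On a disc in $\Sigma_0$, the quotient of two linear integrals is thus independent of $t$, and so constant.

Let $k\geq2$ and $m=\lfloor k/2\rfloor$. If Lemma \ref{degenerate} applies, then the case $k=1$ gives $n\leq k<(m+1)^2$. Otherwise there are four cases.

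\vskip3pt
{\em Case 1: $s=2$.} By (\ref{adj}), $R_p$ is a single point with $e=2$. If $k$ is odd, then $b$ is odd, and Lemma \ref{congruence} gives $d\leq k-1$. So $d\leq2m$ for either parity, and $n\leq\nu_2(2m)=(m+1)^2$.

\vskip3pt
{\em Case 2: $s\geq3$ and $k\neq3,5$.} Here $n\leq(k+2)(k+3)/6<(m+1)^2$. The last inequality reduces to $m>0$ for even $k$, and to $m^2-m-3>0$ for odd $k$.

\vskip3pt
{\em Case 3: $s\geq3$ and $k=5$.} Suppose $n\geq9$. We have $\nu_3(5)=9$, $\nu_4(5)=8$ and $\nu_3(4)=7$. So $d=5$, $s=3$, and equality holds throughout (\ref{step}). Hence $\delta=0$ and $r=2$. A point of $R_p$ then has $e=2$ or $e=3$, and neither divides $b=5$. Lemma \ref{congruence} gives $d\leq4$, a contradiction. Thus $n\leq8$.

\vskip3pt
{\em Case 4: $s\geq3$ and $k=3$.} If $d\leq2$, then $n\leq\nu_3(2)=3$. Let $d=3$. As $b=1$, Lemma \ref{congruence} gives $r=0$, and (\ref{adj}) gives $\delta>0$. The second inequality in (\ref{step}) is then strict for $j=0$, so
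\[
n\leq3+h^0(Z,L-C)\leq4.
\]
Equality requires $r=0$, $d=s=3$, and that $L-C$ is effective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}(b) and (c)]
Let $k\geq2$ and $n=(m+1)^2$. By the previous proof, we are in Case 1 or Case 4.

\vskip3pt
{\em Case 1.} By Proposition \ref{surface}(ii), $|C|$ maps $Z$ birationally onto a quadric in $\PP^3$, and maps each $C_p$ isomorphically onto a smooth plane section. This section misses the vertex, if there is one, and $C_p$ misses the contracted curves. The canonical class of a quadric is $\OO(-2)$. So, with $w_i$ as in (\ref{cofactor}), there is a real rational two--form $\omega$ on $Z$ such that $f_p^*\dv\omega=-2\dv(w_0)_p$. By (\ref{hurwitz}), the function $\ell=j_\omega w_0^2$ is a linear form with divisor $R_p$. Since $\xi j_\omega=0$,
\begin{equation}\label{ell}
\xi\ell=2\lambda\ell.
\end{equation}

Equality in (\ref{count}) shows that $d=2m$, that $V=H^0(Z,L)$, and that $L-mC$ has a non--zero section. This section has no zeros on a generic $C_p$, because $(L-mC)\cdot C=0$. Its product with $w_0^m$ is $\tilde\kappa$ for some $\kappa\in V$. By (\ref{gcd}) and Lemma \ref{congruence},
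\[
\kappa=\phi\,\ell^{\,k-2m}w_0^m,
\]
where $\phi$ is a function on $U$, which we may assume to have no zeros. Applying $\xi$ gives $(2k-3m)\lambda=-d\phi/\phi$, so $\lambda$ is closed. By (\ref{cofactor}) and (\ref{ell}), we can rescale the $w_i$ by a common factor, and $\ell$ by another, so that they all become integrals of $\nabla$.

The forms of degree $l$ in the $w_i$, modulo the equation of the quadric, give $(l+1)^2$ independent integrals of degree $2l$. Their products with $\ell$ give as many of degree $2l+1$. This proves (b), and also (c) in this case.

\vskip3pt
{\em Case 4}, for a metric with quadratic form $H$. Write $L\sim C+T$, where $T$ is effective and $T\cdot C=0$. As $L$ has no base points, $T^2=L\cdot T\geq0$. The Hodge index theorem gives $T=0$, so $L\sim C$. Since $d=k$, the divisor
\[
\Delta=\dv(H^3/\kappa_0^2)+2\dv\tilde\kappa_0\sim2L
\]
satisfies $f_p^*\Delta=3\dv H_p$. The form $H_p$ has two simple zeros, and $R_p=0$. By Lemma \ref{mult}, the components of $\Delta$ which meet $C_p$ have coefficient $3$, and their reduced sum $B$ satisfies $f_p^*B=\dv H_p$. So $L\cdot B=2$. All other components are contracted by $\pi:Z\to\PP(V^*)=\PP^3$.

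We claim that $\pi(B)$ lies in a plane. It has degree at most two, so the only alternative is that $B=B_1+B_2$ is mapped onto two skew lines. In that case write $\Delta=\Delta_1+\Delta_2$, where $\Delta_1$ collects the components mapped into $\pi(B_1)$. The supports of $\Delta_1$ and $\Delta_2$ are disjoint. Hence $\Delta_1\cdot\Delta_2=0$ and $\Delta_i^2=2L\cdot\Delta_i=6$, which contradicts the Hodge index theorem.

A plane containing $\pi(B)$ is given by a non--zero $\kappa\in V$, and $\kappa_p$ vanishes at both zeros of $H_p$ for all $p\in U$. So $\kappa/H$ is a non--zero linear integral. Its real or imaginary part gives a Killing vector.
\end{proof}

\section{Examples}\label{sec_ex}
The following examples attain the bounds (b), (c) and (d), and so complete the proof of Theorem \ref{main}.

\subsection*{Example 1. Projectively flat connections}
On the region $X^2+4Y>0$ let $u=\frac12(\sqrt{X^2+4Y}-X)$, so that $u_X+uu_Y=0$. The linear form $\ell=\dot Y-u\dot X$ satisfies $\xi_0\ell=-u_Y\dot X\,\ell$. Change the flat connection by
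\[
\Upsilon=-\frac{u_Y}{2k}\,dX.
\]
The new connection is not special, because $u_{YY}\neq0$. By (\ref{change}), every element of $\ell\,\mathcal P_{k-1}$ is an integral. Thus $n_k=k(k+1)/2$.

\subsection*{Example 2. A connection which is extremal in all degrees}
On the half--plane $Y>X$ consider the geodesic equations
\[
\ddot Y=0,\qquad 2(Y-X)\ddot X=2\dot X^2-3\dot X\dot Y.
\]
With $\mu=2(Y-X)\dot X$, the second one reads $\dot\mu=-\dot X\dot Y$. It follows that
\[
\kappa_1=\dot Y,\qquad\kappa_2=X\dot Y+\mu,\qquad Q=\tfrac13X^3\dot Y^2+X^2\dot Y\mu+Y\mu^2
\]
are integrals. They are algebraically independent, since $(X,Y,\kappa_1,\kappa_2)$ are coordinates on the tangent bundle in which $\p Q/\p Y=\mu^2$. Counting monomials of degree $k$ in the velocities gives
\[
n_k\geq\nu_2(k)=\lfloor(k+2)^2/4\rfloor.
\]
The one--form $\Gamma^b_{ba}dX^a=(\frac34dY-dX)/(Y-X)$ is not closed, so the connection is not special. As $n_1\geq2$, Theorem \ref{main}(b) shows that it is not projectively flat. It therefore attains the bound (c) for every $k$.

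\subsection*{Example 3. A Darboux--Koenigs metric}
The metric $X(dX^2+dY^2)$ on $X>0$ belongs to the classical list \cite{Koenigs}. Its Gaussian curvature is $1/(2X^3)$. Put $p_1=X\dot X$ and $p_2=X\dot Y$. The linear integral $p_2$ is accompanied by
\[
H=\frac{p_1^2+p_2^2}{X},\qquad Q_1=2p_1p_2-YH,\qquad Q_2=4p_2(Yp_1-Xp_2)-Y^2H.
\]
The functions $p_2,H,Q_1$ are independent. So the relations among the four quadratic integrals $p_2^2,H,Q_1,Q_2$ are generated by the irreducible quadric
\[
Q_1^2+HQ_2+4(p_2^2)^2=0.
\]
Forms of degree $m$ in these four integrals span a space of dimension $(m+1)^2$, and so do their products with $p_2$. Hence $n_{2m}=n_{2m+1}=(m+1)^2$, which is the bound (d).

\end{document}
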